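# Mixed Poincaré series of character stacks with arbitrary local monodromies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Scognamiglio computed the E-series of the $\mathrm{GL}_n$-character stacks of a punctured Riemann surface with semisimple, possibly non-generic, local monodromies, and conjectured a formula for their mixed Poincaré series. We prove this conjecture in every rank and genus. We also remove the semisimplicity hypothesis: one identity of symmetric functions gives the mixed Poincaré series for all tuples of conjugacy classes, with coefficients in the intersection complexes of their closures. In genus at least two we deduce the mixed Poincaré polynomials of the intersection cohomology of all the corresponding character varieties.

## 1. Introduction

Let $\Sigma$ be a compact Riemann surface of genus $g\ge0$ and let $D=\{p_1,\dots,p_k\}\subset\Sigma$, with $k\ge1$. For any $k$-tuple $\mathcal C$ of conjugacy classes of $\mathrm{GL}_n=\mathrm{GL}_n(\mathbb C)$, put
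$$R_{\mathcal C}=\Big\{(A_l,B_l,X_i)\in \mathrm{GL}_n^{2g}\times\prod_i\overline{\mathcal C_i}\ \Big|\ \prod_l[A_l,B_l]\prod_iX_i=1\Big\}.$$
The character stack is $\mathcal M_{\mathcal C}=[R_{\mathcal C}/\mathrm{GL}_n]$ and the character variety is $M_{\mathcal C}=R_{\mathcal C}/\!/\mathrm{GL}_n$. Set
$$d_{\mathcal C}=(2g-2)n^2+\sum_i\dim\mathcal C_i .$$

Let $\mathcal I_{\mathcal C}$ be the pull-back to $\mathcal M_{\mathcal C}$ of the intersection complex of $\prod\overline{\mathcal C_i}$. Intersection complexes are always normalised to be $\mathbb Q$ in degree $0$ on the smooth locus. Thus $\mathcal I_{\mathcal C}=\mathbb Q$ when the classes are semisimple.

The mixed Poincaré series of a graded mixed Hodge structure $V$ is $\sum\dim \mathrm{gr}^W_mV^j\,q^{m/2}t^j$. We write $H_c(\mathcal M_{\mathcal C},\mathcal I_{\mathcal C};q,t)$ and $IH_c(M_{\mathcal C};q,t)$ for those of $H_c^*(\mathcal M_{\mathcal C},\mathcal I_{\mathcal C})$ and $IH_c^*(M_{\mathcal C})$. The E-series is the value at $t=-1$.

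### 1.1. Review of the generic case

Let $\tilde H_\lambda$ be the modified Macdonald polynomials, and let $a,l$ denote the arm and leg of a box. Hausel, Letellier and Rodriguez-Villegas [HLRV], extending [HRV], introduced
$$\Omega(z,w)=\sum_\lambda\prod_{\square\in\lambda}\frac{(z^{2a+1}-w^{2l+1})^{2g}}{(z^{2a+2}-w^{2l})(z^{2a}-w^{2l+2})}\prod_{i=1}^k\tilde H_\lambda(\mathbf x_i;z^2,w^2),$$
$$\mathbb H(z,w)=\sum_{n\ge1}\mathbb H_n(z,w)=(z^2-1)(1-w^2)\operatorname{Log}\Omega(z,w).$$
Here $\mathbb H_n$ has degree $n$ in each alphabet $\mathbf x_i$. They conjectured that $\mathbb H$ gives the mixed Poincaré series for generic semisimple $\mathcal C$, and proved this for the E-series. Letellier [Le2] extended both statements to generic tuples of arbitrary classes.

The specialisation $q=1$ is due to Schiffmann, Mellit and Ballandras [Sch, Me, Ba]. For one generic central class, Schiffmann and Vasserot [SV] recently determined the pure part. The weight filtration is described by the $P=W$ theorem [MaS, HMMS], which Su [Su] has extended to all generic tuples.

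### 1.2. The non-generic case

For one central class, the E-series was found in [HRV] and the Poincaré series by Davison, Hennecart and Schlegel Mejia [DHS1]. The latter result uses non-abelian Hodge theory, which does not preserve weights.

Scognamiglio [Sc, Theorem 1.3.3] computed the E-series for every semisimple $\mathcal C$. He conjectured a formula for the mixed Poincaré series [Sc, Conjecture 1.3.5] and checked it for one family with $g=0$, $k=4$, $n=2$. He also asked for a formulation by symmetric functions, with a view to non-semisimple classes [Sc, §1.4].

### 1.3. Main results

Fix a finite set $\Gamma\subset\mathbb C^*$ of allowed eigenvalues. Let each $\mathbf x_i$ be the union of infinite alphabets $\mathbf x_{i,\gamma}$, for $\gamma\in\Gamma$. The *determinant* of a monomial of degree $n_{i,\gamma}$ in $\mathbf x_{i,\gamma}$ is $\prod_{i,\gamma}\gamma^{n_{i,\gamma}}$. Define
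$$\mathbb B=\text{the sum of the terms of determinant }1\text{ in }\mathbb H\big(t\sqrt q,1/\sqrt q\big).$$
If the Jordan blocks of $\mathcal C_i$ with eigenvalue $\gamma$ form the partition $\lambda_{i,\gamma}$, put
$$s_{\mathcal C}=\prod_{i,\gamma}s_{\lambda'_{i,\gamma}}(\mathbf x_{i,\gamma}),$$
a product of Schur functions of the conjugate partitions. The Adams operation $\psi_e$ raises every variable, including $q$ and $t$, to the power $e$. Fractions are expanded in powers of $(qt^2)^{-1}$.

#### Character stacks

**Theorem 1.3.1.** *Let $\mathcal C$ run over all $k$-tuples of conjugacy classes of $\mathrm{GL}_n$, $n\ge0$, with eigenvalues in $\Gamma$. The groups $H_c^*(\mathcal M_{\mathcal C},\mathcal I_{\mathcal C})$ are of Hodge–Tate type, and*
$$\sum_{\mathcal C}\frac{H_c(\mathcal M_{\mathcal C},\mathcal I_{\mathcal C};q,-t)}{(qt^2)^{d_{\mathcal C}/2}}\,s_{\mathcal C}=\operatorname{Exp}\Big(\frac{qt^2}{qt^2-1}\,\mathbb B\Big).$$

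Specialise each $\mathbf x_{i,\gamma}$ to a single variable $y_{i,\gamma}$. Then $s_{\mathcal C}$ vanishes unless $\mathcal C$ is semisimple, and we obtain the following.

**Corollary 1.3.2.** *Let $\mathcal C$ be semisimple, and let $\nu_{i,\gamma}$ be the multiplicity of $\gamma$ in $\mathcal C_i$. Then*
$$\frac{H_c(\mathcal M_{\mathcal C};q,-t)}{(qt^2)^{d_{\mathcal C}/2}}=\operatorname{Coeff}_{y^\nu}\operatorname{Exp}\Big(\sum_\mu\frac{qt^2\,\mathbb H_\mu(t\sqrt q,1/\sqrt q)}{qt^2-1}\,y^\mu\Big).$$
*Here $\mu$ runs over the non-zero arrays of natural numbers with equal row sums and $\prod\gamma^{\mu_{i,\gamma}}=1$, and $\mathbb H_\mu=\langle\mathbb H,\prod h_{\mu_{i,\gamma}}(\mathbf x_i)\rangle$.*

Taking partial sums along rows turns these arrays into the dimension vectors of [Sc]. So the corollary is Scognamiglio's conjecture, and its value at $t=1$ is his main theorem. The conjectures of [HLRV] and [Le2] are the generic coefficients of Theorem 1.3.1; we do not assume them.

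#### Character varieties

**Theorem 1.3.3.** *Let $g\ge2$. With $\mathcal C$ as in Theorem 1.3.1 and $n\ge1$,*
$$\sum_{\mathcal C}\frac{IH_c(M_{\mathcal C};q,-t)}{(qt^2)^{d_{\mathcal C}/2+1}}\,s_{\mathcal C}=1-\operatorname{Exp}(-\mathbb B).$$

For one central class, an identity of this shape relating intersection cohomology to BPS cohomology follows from the freeness theorem of [DHS1]. For $g\le1$ the formula needs correction terms, presumably those of the Kac–Moody description in [DHS2]. We do not prove such a formula.

### 1.4. Overview of the proof

In §3 we count parabolic bundles over $\mathbb F_q$ with a nilpotent endomorphism and a section. Without the section this is the setting of [Sch, Me]. With it, the sum over all bundles converges $p$-adically and produces $\Omega$ exactly. The idea that sections should detect the second variable comes from the conjectural derivation of $\Omega$ from stable pairs in [CDP, CDDP].

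In §4 we deduce the character of $S_n^k$ on the graded pieces of the perverse filtration for parabolic Higgs bundles. The Fourier transform argument follows [HLRV].

In §5 we transfer this character to stable flagged local systems with arbitrary eigenvalues. We then decompose the cohomology of the stacks, equivariantly and for all eigenvalues at once. Springer theory separates the conjugacy classes. Theorem 1.3.3 is proved in §6, and §7 gives an example.

## 2. Preliminaries and notations

### 2.1. Symmetric functions

Put $\mathsf m=(1-Q)(1-T)$. We use the following facts on $\tilde H_\lambda(\mathbf x;Q,T)$, for which see [GHT, HLRV]. One has $\tilde H_\lambda(1,0,\dots)=1$ and
$$\operatorname{Exp}\Big(-\frac{\mathbf x_1\mathbf x_2}{\mathsf m}\Big)=\sum_\lambda\frac{\tilde H_\lambda(\mathbf x_1)\tilde H_\lambda(\mathbf x_2)}{\prod_\square(Q^{a+1}-T^l)(Q^a-T^{l+1})}.\tag{2.1}$$
The operator $D_0f=\operatorname{Coeff}_{y^0}\big(f[\mathbf x+\mathsf m/y]\operatorname{Exp}(-y\mathbf x)\big)$ acts on $\tilde H_\lambda$ by $1-\mathsf m\sum_{(i,j)\in\lambda}Q^{j-1}T^{i-1}$. Directly from its definition, acting on $\mathbf x_1$,
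$$D_0\operatorname{Exp}\Big(-\frac{\mathbf x_1\mathbf x_2}{\mathsf m}\Big)=\operatorname{Exp}\Big(-\frac{\mathbf x_1\mathbf x_2}{\mathsf m}\Big)\sum_{n\ge0}e_n(\mathbf x_1)e_n(\mathbf x_2).\tag{2.2}$$
Finally, $\mathbb H(z,w)=\mathbb H(w,z)$.

Let $I=\{1,\dots,k\}\times\{1,\dots,n\}$, with its action of $\mathsf W=S_n^k$. A non-empty subset $S\subset I$ is *balanced* if it meets every row in the same number $n_S$ of elements. We write $\xi(S)=\sum_{a\in S}\xi_a$ and $\sigma^S=\prod_{a\in S}\sigma_a$. The letter $\Pi$ denotes a partition of $I$ into balanced subsets.

We write $\operatorname{char}$ for the Frobenius characteristic. For $\tau\in\mathsf W$, let $p_\tau$ be the product of the power sums given by its cycle types. On characteristics, $\operatorname{Exp}$ corresponds to the operation $V\mapsto\bigoplus_\Pi\bigotimes_{S\in\Pi}V_S$. Taking traces gives
$$\langle\operatorname{Exp}F,p_\tau\rangle=\sum_{\Pi=\tau\Pi}a_F(\Pi),\qquad a_F(\Pi)=\prod_S\psi_e\langle F,p_{\tau^e|S}\rangle.\tag{2.3}$$
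In the product, $S$ runs over representatives of the $\tau$-orbits of blocks, and $e$ is the length of the orbit.

### 2.2. Summation on lattices

Let $K$ be a field. Call $\varphi:\mathbb Z^s\to K$ *summable* if the convolution $P*\varphi$ has finite support for some $P\in K[\mathbb Z^s]$ with non-zero augmentation $P(1)$. Put
$$\sum\varphi=P(1)^{-1}\sum(P*\varphi).$$
This does not depend on $P$. It is linear and invariant under translation.

**Lemma 2.2.1.**

1. *If $K$ lies in a complete non-archimedean field and a summable $\varphi$ tends to $0$, then $\sum\varphi$ is the ordinary sum.*
2. *If $\varphi(d+e)=c\varphi(d)$ for all $d$, with fixed $e$ and $c\ne1$, then $\sum\varphi=0$.*
3. *If $\varphi(d,e)$ and all its slices $\varphi(\cdot,e)$ are summable, then $\sum\varphi=\sum_e\sum_d\varphi(d,e)$.*

*Proof.* For (1), take the ordinary sum of $P*\varphi$. For (2), take $P$ to be the translation minus $c$. For (3), apply $\sum_d$ to $P*\varphi$. ∎

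Put $d_0=0$. A function on $\mathbb Z^s$ is *tame* if it is a $\mathbb Q$-linear combination of functions $q^{\ell(d)}1_P(d)$. Here $q$ is a fixed prime power, $\ell$ is an integral linear form, and $P$ is a polyhedron defined by inequalities $d_i-d_j\ge b$ with $0\le i,j\le s$. Products of tame functions are tame.

**Lemma 2.2.2.** *If $\varphi$ is tame, then $\varphi(d)z^d$ is summable over $\mathbb Q(z_1,\dots,z_s)$. Summability and the sum are preserved by any monomial substitution which makes no product $\prod_{j\in J}z_j$, $J\ne\emptyset$, constant.*

*Proof.* It suffices to treat $1_P$. Cutting $P$ by the signs of the $d_i$, we may assume that it contains no line. Its recession cone is generated by vectors $\pm1_J$. The lattice points of $P$ form a finitely generated module over the monoid generated by these vectors. Hence $\prod_{J\neq\emptyset}(1-\prod_{j\in J}z_j)\sum_{d\in P}z^d$ is a Laurent polynomial. ∎

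Now let $P_m$ be defined by finitely many inequalities $d_i-d_j\ge am+b$, with $a,b\in\mathbb Z$. Let $c\in\mathbb Z^s$ and $c_0=0$. If $c_i-c_j<a$ for one of the inequalities, put $P_m^c=\emptyset$. Otherwise let $P_m^c$ be defined by those inequalities for which $c_i-c_j=a$.

**Lemma 2.2.3.** *For $m\gg0$,*
$$\sum_{d\in P_m}z^d=\sum_c\sum_{d\in P^c_m}z^d,$$
*and only a finite set of $c$, independent of $m$, contributes.*

*Proof.* By Brion's theorem [Bar], the sum over a rational polyhedron is the sum of the sums over its tangent cones at the vertices. It is zero if there is no vertex.

A vertex of $P_m$ is determined by equalities along a spanning tree on $\{0,\dots,s\}$. So it has the form $mc+e$, with $(c,e)$ in a finite set independent of $m$. A vertex of $P_m^c$ has the same form, with the same $c$. For $m\gg0$, the polyhedra $P_m$ and $P_m^c$ coincide near each such point $mc+e$. Thus the two sides involve the same cones. ∎

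## 3. Counting parabolic bundles with a section

### 3.1. Statement

Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $\mathbb F_q$, with $q\ge3$. Write its zeta function as
$$\zeta(y)=\frac{\prod_{l=1}^{2g}(1-\beta_ly)}{(1-y)(1-qy)}.$$
Fix distinct rational points $p_0,p_1,\dots,p_k$, and write $E(m)=E(mp_0)$.

Fix an integer $r$ larger than the ranks considered. In this section a *bundle* is a vector bundle with a flag of $r$ steps, repetitions allowed, at each of $p_1,\dots,p_k$. The dimensions of the graded pieces at $p_i$ form its *type* $\nu_i\in\mathbb N^r$. The symbols $\deg E$, $h^j(E)$ and $\chi(E)$ refer to the underlying vector bundle.

These objects are the vector bundles on the $r$-th root stack of $X$ along $p_1+\dots+p_k$, and $H^0(E)=\operatorname{Hom}(\mathcal O,E)$. For bundles of ranks $n_A,n_B$, Riemann–Roch reads
$$\chi(A,B)=(1-g)n_An_B+n_A\deg B-n_B\deg A+\sum_i\epsilon(\nu_i(A),\nu_i(B)),\tag{3.1}$$
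where the bilinear form $\epsilon$ depends only on $r$. Serre duality reads $\operatorname{Ext}^1(A,B)=\operatorname{Hom}(B,A\otimes\omega_X)^*$, where $\omega_X$ is the canonical bundle of the root stack. Tensoring with $\omega_X$ rotates the types. It adds to the degree $(2g-2)n_A$ and a fixed linear form in each $\nu_i$.

A bundle splits if its Harder–Narasimhan slopes have a large gap. So in each rank there are finitely many indecomposable bundles up to twisting by $\mathcal O(1)$. Choose representatives, and write $E=\bigoplus_{j=1}^sI_j(d_j)$.

A sum over bundles of given rank is then a finite sum, over $(I_1,\dots,I_s)$, of sums over $d\in\mathbb Z^s$. Each term is divided by the number of orderings of the summands of $E$. *All sums over bundles, or tuples of bundles, are taken in the sense of §2.2.* The functions $|\operatorname{Hom}(E,E')|^{\pm1}$ are tame, by (3.1) and Serre duality. So are $|\operatorname{Aut}E|^{-1}$ and the number $\operatorname{nil}(E)$ of nilpotent endomorphisms, since the ratios of $|\operatorname{Aut}E|$ and $\operatorname{nil}(E)$ to $|\operatorname{End}E|$ depend on $d$ only through the equalities $d_i=d_j$.

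Put $Q=u^{-1}$, $T=qu$, and
$$\operatorname{wt}(E)=q^{h^0(E)}u^{\chi(E)}=T^{h^0(E)}Q^{h^1(E)},$$
$$Z=\sum_nZ_n=\sum_E\frac{\operatorname{nil}(E)}{|\operatorname{Aut}E|}\operatorname{wt}(E)\prod_i\mathbf x_i^{\nu_i(E)},$$
where $Z_n$ is the part of rank $n$.

Let $p$ be the characteristic. Embed $\mathbb Q(u)$ in $\mathbb C_p$ so that $|Q|,|T|<1$. In fixed rank, $\operatorname{nil}(E)/|\operatorname{Aut}E|$ takes finitely many values, and only finitely many $E$ have $h^0+h^1$ below a given bound. So $Z_n$ converges in $\mathbb C_p$.

**Theorem 3.1.1.** *We have*
$$Z=\sum_\lambda c_\lambda(X)\prod_{i=1}^k\tilde H_\lambda(\mathbf x_i;Q,T),\qquad c_\lambda(X)=\prod_{\square\in\lambda}Q^{(2a+1)(g-1)}\zeta(Q^{-a-1}T^l).$$

### 3.2. Chains of bundles

**Lemma 3.2.1.** *Fix a bundle $A$, and let $E$ have fixed rank $a$ and fixed types. The Laurent expansion at $x=0$ of*
$$\sum_E\frac{|\operatorname{Hom}(A,E)|}{|\operatorname{Aut}E|}x^{\deg E}$$
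*is the sum of $x^{\deg E}$ over the isomorphism classes of generically surjective maps $A\to E$.*

*Proof.* Let $\mathcal T_\ell$ be the class of bundles all of whose quotient bundles have slope at least $-\ell$. It is stable under extensions and quotient bundles, and $\mathcal T_\ell=\mathcal T_0(-\ell)$. The part $\Phi_\ell$ of the sum with $E\in\mathcal T_\ell$ converges in $\mathbb Q((x))$.

Suppose $A\in\mathcal T_{\ell_0}$ and $\ell\ge\ell_0$. Sort the maps by the saturation $J$ of their image. Since $J\in\mathcal T_\ell$, we have $E\in\mathcal T_\ell$ if and only if $E/J=R(-\ell)$ with $R\in\mathcal T_0$. The groupoid of extensions of $R(-\ell)$ by $J$ has volume $q^{-\chi(R(-\ell),J)}$. Therefore, with $j$ the rank of $J$,
$$\Phi_\ell=\sum_{j=0}^a(q^jx)^{-(a-j)\ell}\,\Psi_j,$$
where the series $\Psi_j$ do not depend on $\ell$, and $\Psi_a$ is the series in the statement.

Choose the indecomposable representatives so that $I_j(d)\in\mathcal T_0$ exactly when $d\ge0$. Split $\mathbb Z^s$ according to the first index at which $\min_jd_j$ is attained, and apply Lemma 2.2.1(3) to that coordinate. The full sum becomes $\Phi_{\ell_0}+\sum_{\ell>\ell_0}(\Phi_\ell-\Phi_{\ell-1})$. For $y\ne1$ we have $y^{\ell_0}+\sum_{\ell>\ell_0}(y^\ell-y^{\ell-1})=0$. So only $\Psi_a$ remains. ∎

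Consider the tree with vertices $\mathbb Z\cup\{\infty\}$ and edges $\{c,c+1\}$ and $\{\infty,0\}$. Orient it in any way. For a finitely supported $v\in\mathbb N^{\mathbb Z}$, put $E_\infty=\mathcal O$ and
$$J_v=\sum_{(E_c)_{c\in\mathbb Z}}\frac{\prod_{c\to c'}|\operatorname{Hom}(E_c,E_{c'})|}{\prod_{c\in\mathbb Z}|\operatorname{Aut}E_c|}\prod_{c\in\mathbb Z} x_c^{\deg E_c}.$$
Here $E_c$ has rank $v_c$, and the family $\boldsymbol\nu_i=(\nu_i(E_c))_c$ is prescribed for each $i$. A *root monomial* is a monomial $q^a(x_cx_{c+1}\cdots x_{c'})^{\pm1}$, with $a\in\mathbb Z$ and $c\le c'$.

**Proposition 3.2.2.** *We have $J_v=0$ unless some partition has exactly $v_c$ boxes of content $c$ for every $c$. In that case*
$$J_v=\kappa^{1-g}\prod_b\zeta(\kappa_b)^{\pm1}\prod_{i=1}^kj(\boldsymbol\nu_i),$$
*where $\kappa$ is a Laurent monomial in $q$ and the $x_c$, the $\kappa_b$ are finitely many root monomials, and $j$ is a function with values in $\mathbb Q(x)$. For fixed $q$ and $r$, these data do not depend on $X$, on $k$ or on the points.*

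*Proof.* The assertion does not depend on the orientation. Indeed,
$$|\operatorname{Hom}(A,B)|=q^{\chi(A,B)}|\operatorname{Hom}(B,A\otimes\omega_X)|.$$
We absorb $\omega_X$ by twisting all bundles on the side of the edge away from $\infty$. By (3.1), this rescales the $x_c$ by powers of $q$, rotates some types, and multiplies by a factor of the permitted form.

We argue by induction on $\sum v_c$, starting from $J_0=1$. Put $w_c=v_{c-1}+v_{c+1}+\delta_{c,0}$. For $v\ne0$,
$$\sum_cv_c(2v_c-w_c)=\sum_c(v_c-v_{c+1})^2-v_0\ge2\max v-v_0>0 .$$
So we can choose $c$ with $w_c<2v_c$. Orient the edges at $c$ towards $c$, and let $A$ be the direct sum of the bundles at its neighbours. It has rank $w_c$.

Sum first over $E_c$, using Lemma 3.2.1 with $a=v_c$ and $x=x_c$. If $w_c<a$, the result is zero. Otherwise factor each generically surjective map through its image $J$. Let $G(A)$ be the vector, indexed by types, of the series $\sum x^{\deg J}$ over the rank $a$ quotient bundles $J$ of $A$. The bundles of rank $a$ containing $J$ are counted by an Euler product. So the sum over $E_c$, as a vector indexed by types, is
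$$\prod_{i=0}^{a-1}\zeta(q^ix)\cdot\mathsf u^{\otimes k}\,G(A).\tag{3.2}$$
The square matrix $\mathsf u$ counts parabolic lattices containing a given one at a marked point, divided by the ordinary Euler factor. It depends only on $q,r,a$.

The constant term of $\mathsf u$ counts flags containing a given flag, so it is unitriangular. Hence $\mathsf u$ is invertible. Its entries are rational functions, as one sees from (3.2) with $k=1$ and $A$ of rank $a$.

Now let $E'$ have rank $w_c-a$. The dual of Lemma 3.2.1 shows that
$$\sum_{E'}\frac{|\operatorname{Hom}(E',A)|}{|\operatorname{Aut}E'|}x^{\deg A-\deg E'}\tag{3.3}$$
counts injections $E'\to A$. The saturations of their images are the kernels of the quotients $J$ above. So (3.3) also has the form (3.2), with $w_c-a$ zeta factors, another invertible rational matrix, and the same $G(A)$, indexed by the types of the kernels.

Eliminate $G(A)$ and sum over the other bundles, using Lemma 2.2.1(3). Let $v'$ be obtained from $v$ by replacing $v_c$ with $w_c-v_c<v_c$. We find that $J_v$ is obtained from $J_{v'}$ by three operations:

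- the substitution $x_c\mapsto x_c^{-1}$, $x_{c\pm1}\mapsto x_cx_{c\pm1}$;
- multiplication by factors $\zeta(q^ix_c)^{\pm1}$;
- the same linear operator on functions of $\boldsymbol\nu_i$, at each marked point.

All three preserve the stated form. Finally, on the content vector of a partition, the involution $v_c\mapsto w_c-v_c$ adds or removes a box of content $c$ when this is possible, and otherwise does nothing. So $v$ is a content vector if and only if $v'$ is. ∎

### 3.3. A linear recurrence

For $m\ge0$, define $Z_n(m)$ like $Z_n$, counting only the nilpotent endomorphisms which lie in $\operatorname{Hom}(E,E(-m))$.

**Lemma 3.3.1.** *Each coefficient of the sequence $(Z_n(m))_{m\ge0}$ satisfies a linear recurrence with constant coefficients and non-zero characteristic roots.*

*Proof.* Let $K=\mathbb F_q((\varpi))\supset O$ be the local field at $p_0$ and its ring of integers, and let $G=\mathrm{GL}_n(K)$. Let $\mathcal Y$ be the space of pairs $(\phi,s)$, with $\phi\in\mathfrak{gl}_n(K)$ nilpotent and $s\in K^n$.

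Let $\mathcal X$ be the set of classes of bundles of the given types with a trivialisation on the formal disc at $p_0$. The group $G$ acts on $\mathcal X$ by regluing, with discrete stabilisers. Give $\mathcal X$ the invariant measure for which the trivialisations of $E$ have volume $1/|\operatorname{Aut}E|$.

For a locally constant, compactly supported function $f$ on $\mathcal Y$, put
$$\Lambda(f)=\int_{\mathcal X}u^{\chi(E)}\sum_{(\phi,s)}f(\phi,s),$$
where $\phi$ is a nilpotent endomorphism and $s$ a section of $E|_{X\setminus p_0}$. The integral means a series over the orbits of an open subgroup of $\mathrm{GL}_n(O)$ fixing $f$.

This series converges in $\mathbb C_p$. To see this, extend $f$ to a locally constant, compactly supported function on the open set of $\mathfrak{gl}_n(K)\times K^n$ where the characteristic polynomial of $\phi$ is $y^n$ modulo $\varpi$. An endomorphism over $X\setminus p_0$ with this property is nilpotent, because the lower coefficients of its characteristic polynomial are regular on $X$ and vanish at $p_0$. So we may sum over all endomorphisms.

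The extended function is a finite combination of indicators of cosets of one lattice $\varpi^b(\mathfrak{gl}_n(O)\oplus O^n)$. Each coset contributes $0$ or $|\operatorname{Hom}(E,E(-b))|\,q^{h^0(E(-b))}$. This is $|\operatorname{End}E|\,q^{h^0(E)}$ times a power of $q$ with bounded exponent. The terms of the series are therefore $O(|\operatorname{wt}(E)|)$, which proves convergence.

Convergent non-archimedean series can be rearranged freely. Hence $\Lambda$ transforms under $G$ by a character $u^{\pm\operatorname{val}\det}$.

The group $G$ has finitely many orbits on $\mathcal Y$. Indeed, decompose $K^n$ into Jordan blocks $K[y]/(y^h)$, and multiply each component of $s$ by a unit to make it a power of $y$. By [BZ, §1], the orbits stratify $\mathcal Y$, and each carries at most a line of distributions with a given character. So the functionals with our character form a finite-dimensional space.

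The dilation $\phi\mapsto\varpi\phi$ acts invertibly on this space. The coefficient of $Z_n(m)$ is the value of $\Lambda$ on the indicator of $\varpi^m\mathfrak{gl}_n(O)\times O^n$. The Cayley–Hamilton theorem gives the recurrence. ∎

### 3.4. Proof of Theorem 3.1.1

*Step 1: factorisation.* For $m\ge1$, every element of $\operatorname{Hom}(E,E(-m))$ is nilpotent. So
$$Z_n(m)=\sum_E\frac{|\operatorname{Hom}(E,E(-m))|}{|\operatorname{Aut}E|}\,q^{h^0(E)}u^{\chi(E)}\prod_i\mathbf x_i^{\nu_i(E)} .$$
On each $\mathbb Z^s$, the summand is $u^{\chi(E)}$ times a combination of products of functions of $d_j$, of $d_j-d_i$ and of $d_j-d_i-m$. Each of these is a combination of functions $q^{ey}$ and $q^{ey}1_{y\ge b}$ of its argument $y$. Thus Lemma 2.2.3 applies term by term.

Write the result in terms of $E=\bigoplus_{c\in\mathbb Z}E_c(mc)$. The lemma replaces $\dim\operatorname{Hom}(A,B(lm))$ by $\chi(A,B(lm))$ if $l>0$, and by $0$ if $l<0$. It treats summands of different $E_c$ as non-isomorphic. For $m\gg0$ we obtain
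$$Z_n(m)=\sum_{\sum v_c=n}\ \sum_{(E_c)}\frac{q^{h^0(E_0)}\prod_c|\operatorname{Hom}(E_c,E_{c+1})|}{\prod_c|\operatorname{Aut}E_c|}\,q^\eta u^{\chi(E)}\prod_i\mathbf x_i^{\nu_i(E)},$$
where
$$\eta=\sum_{c>0}\chi(E_c(mc))+\sum_{c'>c+1}\chi(E_c(mc),E_{c'}(mc'-m))-\sum_{c'>c}\chi(E_c(mc),E_{c'}(mc')).$$
By (3.1), $q^\eta u^{\chi(E)}$ has the form
$$\theta^m\kappa^{1-g}\prod_c(q^{e_c}u)^{\deg E_c}\prod_iq^{\epsilon'(\boldsymbol\nu_i)}.$$
The monomials $\theta,\kappa$, the integers $e_c$ and the function $\epsilon'$ depend only on $v$.

Apply Proposition 3.2.2 with $x_c=q^{e_c}u$. Root monomials remain non-constant, so the zeta factors remain finite and non-zero. Since $J_v$ is regular at this specialisation by Lemma 2.2.2, the case $k=1$ shows that $j$ is regular there too. Hence
$$Z_n(m)=\sum_{|\lambda|=n}\theta_\lambda^m\,b_\lambda(X)\prod_if_\lambda(\mathbf x_i),\qquad b_\lambda(X)=\kappa_\lambda^{1-g}\prod_{(a,h)}\zeta(q^au^h)^{\pm1}.\tag{3.4}$$
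The polynomials $f_\lambda$, the monomials $\theta_\lambda,\kappa_\lambda$ and the list of exponents do not depend on the pointed curve. By the functional equation of $\zeta$, we may take every $h>0$. By Lemma 3.3.1, (3.4) holds for all $m\ge0$. From now on $m=0$.

*Step 2: the projective line with two points.* A bundle on $\mathbb P^1$ with two flags is a sum of line bundles $\mathcal O(\frac arp_1+\frac brp_2)$, with $(a,b)\in\mathbb Z^2/\mathbb Z(r,-r)$. We use the Krull–Schmidt theorem and the identities
$$\sum_j\frac{q^{j^2-j}}{|\mathrm{GL}_j(\mathbb F_q)|}y^j=\operatorname{Exp}\Big(\frac y{q-1}\Big),\qquad\sum_{j\ge0}T^j+\sum_{j>0}Q^j=\frac{1-q}{\mathsf m}.$$
They give $Z=\operatorname{Exp}(-\mathbf x_1\mathbf x_2/\mathsf m)$. In degree $n$ this tensor is non-degenerate, and its rank is the number of terms in (3.4). So the $f_\lambda$ form a basis of the symmetric polynomials of degree $n$.

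*Step 3: a third point.* Let the flag at $p_3$ consist of one line. Consider an indecomposable bundle of rank $n$, and decompose it as $\bigoplus L_j$ after forgetting this line. All coordinates of the line are non-zero. If $\operatorname{Hom}(L_i,L_j)\ne0$ for some $i\ne j$, a map not vanishing at $p_3$ gives an automorphism which kills a coordinate. So the $L_j$ form an antichain for the product order on pairs $(a,b)$. Conversely, each antichain gives exactly one indecomposable bundle, and its endomorphism ring is $\mathbb F_q$.

An antichain of size $n$ lifts to a sequence $(a_j,b_j)_{j\in\mathbb Z}$ with $a_j$ strictly increasing, $b_j$ strictly decreasing, and $(a_{j+n},b_{j+n})=(a_j+r,b_j-r)$. It is given by two $n$-element sets of residues modulo $r$ and a relative shift of the two sequences. There is one shift for each total degree. The degrees of the $L_j$ differ by at most one, so $h^0=0$ or $h^1=0$.

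These bundles therefore have total weight $\frac{1-q}{\mathsf m}e_n(\mathbf x_1)e_n(\mathbf x_2)$. Let $\rho_\lambda$ be the coefficient of $x_1x_2^{|\lambda|-1}$ in $f_\lambda$. By Krull–Schmidt and (2.2),
$$\sum_{\lambda\ne\emptyset} b_\lambda(\mathbb P^1)\rho_\lambda f_\lambda(\mathbf x_1)f_\lambda(\mathbf x_2)=\frac{1-D_0}{\mathsf m}\sum_\lambda b_\lambda(\mathbb P^1)f_\lambda(\mathbf x_1)f_\lambda(\mathbf x_2).$$
So each $f_\lambda$ is an eigenvector of $D_0$.

The eigenvalues of $D_0$ remain distinct at $Q=u^{-1}$, $T=qu$, since they still determine the lengths of the diagonals of the partition. A trivial flag at $p_3$ gives back the count of Step 2, so $f_\lambda(1,0,\dots)=1$. After reindexing (3.4), we conclude that $f_\lambda=\tilde H_\lambda$.

*Step 4: conclusion.* Now (2.1) gives $b_\lambda(\mathbb P^1)=c_\lambda(\mathbb P^1)$. The elements $q$, $u$ and $1-q^au^h$, for $a\in\mathbb Z$ and $h>0$, are multiplicatively independent: in a relation, take $h$ maximal and consider the zero $u=q^{-a/h}e^{2\pi i/h}$. Hence so are $q$, $u$ and the $\zeta_{\mathbb P^1}(q^au^h)$. Thus $b_\lambda$ and $c_\lambda$ have the same monomial and the same zeta factors, and they agree for every $X$. ∎

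## 4. Parabolic Higgs bundles

We may assume $1\in\Gamma$. Both main theorems for $k$ points follow from those for $k+1$ points: specialise $\mathbf x_{k+1,1}$ to $(1,0,\dots)$ and the other new alphabets to $0$. So **from now on $k$ is even and $k\ge4$**. Put
$$N=N_n=(g-1)n^2+k\binom n2+1 .$$

### 4.1. Results from the literature

Fix $d\in\mathbb Z$ and generic weights $\alpha_{i,1}>\dots>\alpha_{i,n}>\alpha_{i,1}-1$. Let
$$\mathcal N\longrightarrow\mathfrak h=\{(\hbar,\xi)\in\mathbb C\times\mathbb C^I\mid\xi(I)+\hbar d=0\}$$
be the moduli space of $\alpha$-stable logarithmic $\hbar$-connections on $(\Sigma,D)$ of rank $n$ and degree $d$, with full flags preserved by the residues. The residue acts on the graded piece $a\in I$ by $\xi_a$. A subbundle whose induced flags jump at $S\subset I$ has parabolic degree $\deg+\alpha(S)$.

Let $\mathcal E$ be a universal bundle, and let $y_a$ be the first Chern classes of the graded pieces. Twist by a rational line bundle so that $c_1(\mathcal E|_{\mathrm{pt}\times\mathcal N})=0$. The *tautological classes* are the $y_a$, of order $1$, and the Künneth components of $\mathrm{ch}_j(\mathcal E)$, of order $j$.

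**(A)** The map $\mathcal N\to\mathfrak h$ is smooth of relative dimension $2N$, and $\mathcal N$ is semiprojective for the scaling action. See [Al] for the construction and [Si, CFW] for the existence of limits. By [HRV2, §1.3], applied over the lines in $\mathfrak h$, the ring $H=H^*(\mathcal N)$ restricts isomorphically to every fibre and to $\mathcal N|_{\hbar=0}$. By Poincaré duality, the compactly supported cohomology groups of the fibres form constant sheaves. We denote their fibre by $H_c$.

**(B)** ([HMMS, §8].) The tautological classes generate $H$. Let $P_0\subset\dots\subset P_{2N}$ be the perverse filtration of the Hitchin map $h$ of $\mathcal N|_{\hbar=0}$. Then $P_iH$ is spanned by the products of tautological classes of total order at most $i$.

**(C)** ([MiS, Theorem 1 and Corollary 2]; see also [MY].) Consider a family of integral locally planar curves whose relative compactified Jacobian $h$ has smooth total space. Then $Rh_*\mathbb Q=\bigoplus\mathcal P_i[-i]$, where $\mathcal P_i$ is the intersection complex of $\bigwedge^iH^1$ of the smooth curves. With $\mathbb L=\mathbb Q(-1)[-2]$, the relative Hilbert schemes $\pi^{[m]}$ satisfy
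$$\sum_mu^m\,R\pi^{[m]}_*\mathbb Q=\frac{\sum_iu^i\,\mathcal P_i[-i]}{(1-u)(1-u\mathbb L)} .$$

The filtration in (B) is also the perverse filtration of each fibre $\mathcal N_{0,\xi}$. Indeed, by smoothness, the summands of $Rh_*\mathbb Q$ have no vanishing cycles along the parameters $\xi$, so they restrict to shifted perverse sheaves. The restriction isomorphism is the direct sum of their restriction maps. We give $H_c$ the perverse filtration, so that $\mathrm{gr}_i^PH_c^j$ is dual to $\mathrm{gr}^P_{2N-i}H^{4N-j}$.

Call $(\hbar,\xi)$ *generic* if each row of $\xi$ has distinct entries and $\xi(S)\notin\hbar\mathbb Z$ for every balanced $S\ne I$. Then all objects are irreducible, and the flags are just orderings of eigenlines. Reordering identifies the fibres over a $\mathsf W$-orbit, and so defines an action of $\mathsf W$ on $H$ and $H_c$. It fixes $\mathrm{ch}(\mathcal E)$ and permutes the $y_a$. By (B), it does not depend on the generic point.

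### 4.2. The character of the perverse filtration

Let $\omega$ be the involution $s_\lambda\mapsto s_{\lambda'}$, applied in every alphabet.

**Proposition 4.2.1.** *For all $d$ and $\alpha$,*
$$\sum_{i,j}u^i(-t)^j\operatorname{char}(\mathrm{gr}^P_iH_c^j)=(ut^2)^N\,\omega\,\mathbb H_n(t\sqrt u,1/\sqrt u).$$

*Proof. Step 1: reduction to a count.* Let $\hbar=0$ and let $\xi$ be generic. By the residue theorem, all spectral curves $C_a\subset\operatorname{Tot}K_\Sigma(D)$ are integral. They have arithmetic genus $N$, and the moduli space is their relative compactified Jacobian. So (C) applies to the family over the generic $\xi$, and to its quotient by the free action of $\mathsf W$.

Over the smooth curves, (C) is Macdonald's canonical isomorphism, and both sides are intermediate extensions. It therefore descends to a finitely generated field. Spread out all the data and reduce to a large finite field $\mathbb F_q$ of large characteristic, obtaining a curve $X$. The Frobenius $F$ acts on $H_c$ and commutes with $\mathsf W$. By tautological generation, it is pure of weight $j$ on $H_c^j$.

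Fix $\tau\in\mathsf W$ and a generic $\xi$ with $\xi_a^q=\xi_{\tau(a)}$. Its rows define regular semisimple orbits $O_i\subset\mathfrak{gl}_n(\mathbb F_q)$. By (C) and the trace formula,
$$\mathcal P_\tau:=\sum_{i,j}(-1)^ju^i\operatorname{tr}(\tau F\mid\mathrm{gr}_i^PH_c^j)=(1-u)(1-qu)\sum_{a,m}|C_a^{[m]}(\mathbb F_q)|\,u^m .$$

A subscheme of length $m$ of $C_a$ amounts to a rank one torsion-free sheaf of Euler characteristic $m+1-N$, with a non-zero section up to scalar. The spectral correspondence turns the last sum into
$$\frac{u^{N-1}}{q-1}\sum_{(E,\theta)}(q^{h^0(E)}-1)u^{\chi(E)}.$$
Here $(E,\theta)$ runs over the classes of Higgs bundles, without flags, with $\operatorname{res}_{p_i}\theta\in O_i$. They have automorphism group $\mathbb F_q^*$ and form finitely many orbits under twisting. On each orbit, Lemma 2.2.1(2) lets us drop the term $-1$. What remains converges in $\mathbb C_p$. Thus
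$$\mathcal P_\tau=u^N(Q-1)(1-T)\sum_E\frac{\operatorname{wt}(E)}{|\operatorname{Aut}E|}\,\#\{\theta\mid\operatorname{res}_{p_i}\theta\in O_i\}.\tag{4.1}$$

*Step 2: Fourier transform.* Let $\Psi:\mathbb F_q\to\mathbb C_p^*$ be a non-trivial character, and put $\hat1_O(y)=\sum_{x\in O}\Psi(\operatorname{tr}xy)$. By Serre duality, the tuples of residues of Higgs fields on $E$ form the annihilator of $\operatorname{End}E$. Each occurs $q^{(g-1)n^2}|\operatorname{End}E|$ times. Therefore
$$\#\{\theta\mid\operatorname{res}_{p_i}\theta\in O_i\}=q^{(g-1)n^2}\sum_{\phi\in\operatorname{End}E}\prod_i\hat1_{O_i}(\phi(p_i)).$$
The formula of Springer and Kazhdan (see [Le1, §7.3]) states that
$$\hat1_{O_i}(y)=\operatorname{sgn}(\tau_i)\,q^{\binom n2}\sum_\eta\Psi\Big(\sum_j\xi_{i,j}\eta_j\Big)G_\eta(y).$$
The sum is over the orderings $\eta$ of the eigenvalues of $y$ with $\eta_j^q=\eta_{\tau_i(j)}$. The number $G_\eta(y)$ is a product over the Frobenius orbits of eigenvalues $c$. An orbit of length $e$ contributes the Green function, over $\mathbb F_{q^e}$, of the nilpotent part of $y$ at $c$, for the cycle type of $\tau_i^e$ on $\eta^{-1}(c)$.

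The Green function of a nilpotent matrix, for a cycle type $\rho$, is the scalar product of $p_\rho$ with the generating function of its stable flags [Mac]. Decompose $(E,\phi)$ into generalised eigenbundles. An orbit of length $e$ gives a bundle over $X\otimes\mathbb F_{q^e}$ with a nilpotent endomorphism, weighted with $u^e$ in place of $u$. By Theorem 3.1.1, this base change is the operation $\psi_e$ on $u,q,\beta_l$. So the sum over $E$ in (4.1) equals
$$\operatorname{sgn}(\tau)\,q^{N-1}\sum_\eta\Psi\Big(\sum_{a\in I}\xi_a\eta_a\Big)\,a_Z(\Pi_\eta).$$
Here $\eta\in\overline{\mathbb F}_q^{\,I}$ satisfies $\eta_a^q=\eta_{\tau(a)}$, and its level sets must form a balanced partition $\Pi_\eta$.

By (2.3), $a_Z(\Pi_\eta)$ is the sum of $a_{\operatorname{Log}Z}(\Pi)$ over the $\tau$-stable refinements $\Pi$ of $\Pi_\eta$. Exchange the two sums. For fixed $\Pi$, we sum $\Psi(\sum_{S\in\Pi}\xi(S)\eta_S)$ over the $\mathbb F_q$-vector space of those $\eta$ which are constant on blocks. By genericity this gives $0$, unless $\Pi=\{I\}$, when it gives $q$. Hence
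$$\mathcal P_\tau=\operatorname{sgn}(\tau)\,T^N(Q-1)(1-T)\,\langle\operatorname{Log}Z,p_\tau\rangle.\tag{4.2}$$

*Step 3: specialisation.* Identity (4.2) holds over every $\mathbb F_{q^e}$. Clear the denominators, which involve only $u$ and $q$, and compare coefficients of $u$. We obtain identities between finite linear combinations of $e$-th powers of Weil numbers.

Distinct exponentials in $e$ are linearly independent, so we may replace each Weil number of weight $j$ by $t^j$. On the left, $F$ becomes $t^j$ on $H^j_c$. On the right, $q$ becomes $t^2$ and $\beta_l$ becomes $t$. This turns $Z$ into $\Omega(1/\sqrt u,t\sqrt u)$, compatibly with the $\psi_e$. Since $\omega p_\tau=\operatorname{sgn}(\tau)p_\tau$ and $\mathbb H$ is symmetric in $z,w$, the result follows. ∎

## 5. Cohomology of character stacks

We use Saito's mixed Hodge modules. For quotient stacks, direct images are defined in each finite range of degrees by Borel approximations, as in [DM].

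### 5.1. Flagged local systems

Fix scalars $\sigma_{i,j}\in\mathbb C^*$. A *flagged local system* is a local system on $\Sigma\setminus D$ with a finite increasing $X_i$-stable filtration near each $p_i$, such that $X_i$ acts on the $j$-th graded piece by $\sigma_{i,j}$. The dimensions $\nu_{i,j}$ of these pieces form its type. Put
$$d_\nu=(2g-2+k)n^2-\sum_{i,j}\nu_{i,j}^2 .$$
Sub-local systems and quotients receive the induced filtrations. Let $\jmath:\Sigma\setminus D\to\Sigma$ be the inclusion.

**Lemma 5.1.1.** *The extensions of a flagged local system $V''$ by another one $V'$ form the stack $[H^1/H^0]$ of a complex with*
$$H^0=\operatorname{Hom}(V'',V'),\qquad H^2=\operatorname{Hom}(V',V'')^*,\qquad-\chi=\tfrac12(d_{\nu'+\nu''}-d_{\nu'}-d_{\nu''}).$$
*Here homomorphisms preserve the flags. If $\mathcal H=\mathcal Hom(V'',V')$, the image of $H^1$ in $H^1(\Sigma\setminus D,\mathcal H)$ contains $H^1(\Sigma,\jmath_*\mathcal H)$.*

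*Proof.* On a circle around $p_i$, the cochain complex of $\mathcal H$ is $[\mathcal H\to\mathcal H]$. Flagged extensions on the circle are described by the subcomplex $[\mathcal H_{\le0}\to\mathcal H_{<0}]$, whose terms are the maps preserving, respectively lowering, the filtration. The required complex is the homotopy fibre product of these subcomplexes with $C^\bullet(\Sigma\setminus D,\mathcal H)$, over the cochains on the circles. This gives $H^0$ and $\chi$.

The subcomplexes for $\mathcal H$ and $\mathcal H^*$ are each other's annihilators, so Poincaré–Lefschetz duality gives $H^2$. The last assertion holds because compactly supported cochains map to our complex. ∎

The construction works in families. Where $H^2=0$, the extensions form a vector bundle stack. For $V'=V''$ it is the deformation complex.

### 5.2. The family of stable flagged local systems

Let $\mathfrak L_n$ be the stack of all local systems of rank $n$ on $\Sigma\setminus D$, and let $\pi:\mathfrak L_n\to L_n$ be its affine quotient. Put
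$$B=\{\sigma\in(\mathbb C^*)^I\mid\sigma^I=1\},\qquad\tilde L=L_n\times_{B/\mathsf W}B .$$
Let $\tilde{\mathfrak L}\to\tilde L$ be the stack of local systems with an invariant full flag at each puncture. Let $\mathcal J$ be the intersection complex of $\tilde L$. It is $\mathsf W$-equivariant.

Call $\sigma$ *regular* if each row has distinct entries. Call it *generic* if moreover $\sigma^S\ne1$ for every balanced $S\ne I$.

Choose $\vartheta\in\mathbb Q^I$, strictly decreasing along rows, such that the slopes $\vartheta(S)/n_S$ of the balanced subsets are distinct. A sub-local system has the slope of its set of jumps. Semistable objects are stable. By geometric invariant theory (see [Ya]), the stable locus of $\tilde{\mathfrak L}$ is $Y\times B\mathbb G_m$, with $f:Y\to\tilde L$ projective. The gerbe is trivial because a graded piece of a flag has weight one.

The map $\rho:Y\to B$ is smooth of relative dimension $2N$. Indeed, for fixed $\sigma$, consider the $\mathrm{SL}_n$-valued map $\prod[A_l,B_l]\prod X_i$. The cokernel of its differential is dual to the traceless flag-preserving endomorphisms. These vanish at stable points.

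**Lemma 5.2.1.** *We have $Rf_*\mathbb Q=\mathcal J$. For every $\sigma$, the complex $\mathcal J|_{\tilde L_\sigma}\otimes\mathbb L^{-N}$ is perverse.*

*Proof.* Since $\rho$ is smooth and $f$ is proper, $Rf_*\mathbb Q$ has no vanishing cycles along any local coordinate function of $B$. Suppose that the support of a simple summand does not dominate $B$. Near its general point, it lies in the zero set of such a function, and then it has non-zero vanishing cycles. So all supports dominate $B$.

Over generic $\sigma$, the map $f$ is an isomorphism. The decomposition theorem gives the first assertion. In the absence of vanishing cycles, restriction equals nearby cycles, which gives the second. ∎

In particular $R\rho_!\mathbb Q$ is $\mathsf W$-equivariant, and the stabiliser $\mathsf W_\sigma$ acts on $H_c^*(Y_\sigma)$.

**Proposition 5.2.2.** *For every $\sigma\in B$, the group $H_c^*(Y_\sigma)$ is of Hodge–Tate type. For suitable $d$ and $\alpha$, there are isomorphisms of $\mathsf W_\sigma$-modules*
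$$\mathrm{gr}^W_{2i}H_c^j(Y_\sigma)\cong\mathrm{gr}_i^PH_c^j .$$

*Proof. Step 1: a chart.* Choose $c\in\mathbb R$ and $\xi^0$ with $\sigma_a=\exp(-2\pi i\xi^0_a)$ and $c<\operatorname{Re}\xi_a^0<c+1$. By equivariance, we may assume that $\operatorname{Re}\xi^0$ is weakly decreasing along rows. Put
$$d=-\xi^0(I),\qquad\alpha=\operatorname{Re}\xi^0+\varepsilon\vartheta,\qquad\Xi=\{\xi\mid\xi(I)=-d,\ |\operatorname{Re}(\xi_a-\xi_a^0)|<\varepsilon\text{ for all }a\}.$$
For small $\varepsilon>0$, the weights $\alpha$ are generic and satisfy the inequalities of §4.1. The exponential identifies the convex set $\Xi$ with a $\mathsf W_\sigma$-stable neighbourhood of $\sigma$.

Deligne's extension [De] identifies flagged local systems over $\Xi$ with flagged logarithmic connections whose residual eigenvalues lie in $\Xi$. It does so in analytic families, because one holomorphic branch of the logarithm is used for all eigenvalues.

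A subconnection with set of jumps $S$ has degree $-\xi(S)$. For small $\varepsilon$, this integer must equal $-\operatorname{Re}\xi^0(S)$. Its parabolic degree is then $\varepsilon\vartheta(S)$, so the two stability conditions agree. We obtain an analytic isomorphism over $\Xi$:
$$Y|_\Xi\cong\mathcal N|_{\{1\}\times\Xi}.$$

By (A), $R^j\rho_!\mathbb Q$ is constant on $\Xi$, with fibre $H_c^j$. At generic points, $\mathsf W_\sigma$ acts by reordering eigenlines. So it acts on this constant sheaf through the action of §4.1.

As $\sigma$ was arbitrary, the sheaves $R^j\rho_!\mathbb Q$ are locally constant on $B$. They are therefore variations of mixed Hodge structure. In particular, their weight filtrations and Hodge numbers are constant on $\Xi$, and may be computed at any one point.

*Step 2: weights.* Take a generic rational point $\xi\in\Xi$, with image $\sigma'\in B$. The local monodromies have finite order. So $Y_{\sigma'}$ carries an algebraic family of representations of a hyperbolic orbifold fundamental group $\Delta$, and $H^*(B\Delta,\mathbb Q)=H^*(\Sigma,\mathbb Q)$.

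We follow Shende [Sh]. The family is a morphism of simplicial schemes $B\Delta\times Y_{\sigma'}\to B\mathrm{GL}_n$, and $H^*(B\Delta)$ has type $(0,0)$. Hence the Künneth components of its $\mathrm{ch}_j$ are Hodge classes of type $(j,j)$. The $y_a$ are algebraic, of type $(1,1)$.

This orbifold bundle differs from $\mathcal E$ by elementary modifications along the eigenlines. Its Chern character is
$$\mathrm{ch}(\mathcal E)+[\mathrm{pt}]\sum_a\xi_ae^{y_a}.$$
So each tautological class of order $j$ differs from a Hodge class of type $(j,j)$ by terms of order $j-1$. By (B), $P_iH$ is spanned by Hodge classes of types $(j,j)$ with $j\le i$, and the monomials in these classes span $H$. It follows that $H$ is of Hodge–Tate type and $W_{2i}=W_{2i+1}=P_i$. Poincaré duality gives the statement for $H_c$. ∎

### 5.3. Decomposition over the space of eigenvalues

Let $\mathcal K$ be the direct image with compact supports of $\mathbb Q$ under $\tilde{\mathfrak L}\to\tilde L$.

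The Grothendieck–Springer space is a small resolution of the variety of invertible matrices with ordered eigenvalues. The direct image of its constant sheaf is thus an intersection complex, and is $S_n$-equivariant. By base change, $\mathcal K$ is $\mathsf W$-equivariant.

For a balanced $S$, let $B_S,\tilde L_S,Y_S,\mathcal J_S,N_S$ be the above objects in rank $n_S$, with eigenvalues indexed by $S$. Direct sum defines finite maps $\oplus:\prod_{S\in\Pi}\tilde L_S\to\tilde L$.

**Proposition 5.3.1.** *There is a $\mathsf W$-equivariant isomorphism*
$$\mathcal K\otimes\mathbb L^{1-N}\cong\bigoplus_\Pi\oplus_*\mathop{\boxtimes}_{S\in\Pi}\Big(\mathcal J_S\otimes\mathbb L^{-N_S}\otimes\bigoplus_{m\ge0}\mathbb L^{-m}\Big).\tag{5.1}$$

*Proof. Step 1: purity and supports.* The Harder–Narasimhan strata of $\tilde{\mathfrak L}$ are indexed by the partitions $\Pi$, with blocks ordered by slope. There are no non-zero maps from larger to smaller slopes. So Lemma 5.1.1 shows that each stratum is an iterated vector bundle stack over $\prod_S(Y_S\times B\mathbb G_m)$.

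By Lemma 5.2.1, the contribution of a stratum to $\mathcal K$ is a sum of copies of $\oplus_*\boxtimes_S\mathcal J_S$ tensored with powers of $\mathbb L$. Hence $\mathcal K$ is pure of weight $0$, and its simple constituents occur in these complexes. It is the sum of its shifted perverse cohomology modules. By averaging, the splitting can be chosen equivariant.

Since $\oplus$ is finite, the support of each constituent dominates some $\prod_{S\in\Pi}B_S$. Since $k\ge2$, a general point of this torus is regular. Therefore both sides of (5.1) are the intermediate extensions of their restrictions to the regular locus. It suffices to compare them there.

*Step 2: the regular locus.* The group $\pi_1(\Sigma\setminus D)$ is free of rank $2e+1$, where $e=g-1+k/2\ge1$. So $\mathfrak L_n$ is the preimage of an open subset of the affine quotient for the quiver with $2e+1$ loops. The Euler form of this quiver is even. The integrality theorem ([MR] and [DM, Theorem A], with zero potential), in its dual form, gives
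$$\bigoplus_{n\ge0}\pi_!\mathbb Q_{\mathfrak L_n}\otimes\mathbb L^{-en^2}\cong\operatorname{Sym}_\oplus\Big(\bigoplus_{n\ge1}IC_{L_n}\otimes\mathbb L^{-en^2}\otimes\bigoplus_{m\ge1}\mathbb L^{-m}\Big).$$
We may replace $en^2$ by $N_n-1=en^2-kn/2$, since the difference is linear in $n$.

Over the regular locus, $\tilde L\to L_n$ is a $\mathsf W$-torsor, and $\tilde{\mathfrak L}=\mathfrak L_n\times_{L_n}\tilde L$. Pull the isomorphism back along this torsor. An unordered direct sum decomposition, together with an ordering of the distinct eigenvalues, determines a partition $\Pi$. So the pull-back is (5.1), with its natural equivariance. ∎

### 5.4. Proof of Theorem 1.3.1

Put $\mathcal K_{\mathcal C}=\pi_!\mathcal I_{\mathcal C}\otimes\mathbb L^{-d_{\mathcal C}/2}$. Let $\sigma\in B$ have entries in $\Gamma$. Then $\mathsf W_\sigma$ is a product of symmetric groups indexed by the pairs $(i,\gamma)$. We take its Frobenius characteristics in the alphabets $\mathbf x_{i,\gamma}$.

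Springer theory [BM] and base change give
$$\mathcal K|_{\tilde L_\sigma}\otimes\mathbb L^{1-N}=\bigoplus_{\mathcal C}V_{\mathcal C}\otimes\mathcal K_{\mathcal C},\qquad\operatorname{char}V_{\mathcal C}=\omega s_{\mathcal C},\tag{5.2}$$
where $\mathcal C$ runs over the tuples with eigenvalues $\sigma$.

Restrict (5.1) to $\tilde L_\sigma$ and take compactly supported cohomology. Only the partitions with $\sigma^S=1$ for every block survive. So
$$\bigoplus_{\mathcal C}V_{\mathcal C}\otimes H_c^*(\mathcal K_{\mathcal C})\cong\bigoplus_{\Pi:\ \sigma^S=1}\ \bigotimes_{S\in\Pi}\Big(H_c^*(Y_{\sigma|S})\otimes\mathbb L^{-N_S}\otimes\bigoplus_{m\ge0}\mathbb L^{-m}\Big).\tag{5.3}$$
By Proposition 5.2.2, this is of Hodge–Tate type.

Take Frobenius characteristics and mixed Poincaré series at $-t$, the sign accounting for the Koszul rule. Sum over $n$ and over the $\mathsf W$-orbits of $\sigma$. Restriction from $\mathsf W$ to the groups $\mathsf W_\sigma$ corresponds to writing $\mathbf x_i$ as the union of the $\mathbf x_{i,\gamma}$. So, by Propositions 4.2.1 and 5.2.2, the modules $H_c^*(Y_\sigma)\otimes\mathbb L^{-N}$ have generating series $\omega\mathbb B$. By §2.1, the right side of (5.3) has generating series
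$$\operatorname{Exp}\Big(\frac{qt^2}{qt^2-1}\,\omega\mathbb B\Big).$$
All terms have even total degree $kn$. On such series, $\omega$ is the $\lambda$-ring automorphism which changes the sign of every power sum. It therefore commutes with $\operatorname{Exp}$. Applying $\omega$ proves the theorem. ∎

## 6. Intersection cohomology of character varieties

In this section $g\ge2$. The dimension estimate below adapts an argument of Crawley-Boevey [CB] to flagged local systems.

### 6.1. Fibres of the semisimplification map

Let $\mathbf x^\nu$ be a monomial of the same degree in each $\mathbf x_i$. Order its variables in each $\mathbf x_i$, and attach the scalar $\gamma$ to the variables of $\mathbf x_{i,\gamma}$. Let $\mathcal M_\nu$ be the stack of flagged local systems of type $\nu$ with these scalars. Let $K_{\mathcal C\nu}$ be the coefficient of $\mathbf x^\nu$ in $s_{\mathcal C}$.

By [BM], the flags of type $\nu$ on a local system with classes $\mathcal C$ form a variety of dimension at most $(d_\nu-d_{\mathcal C})/2$. It has exactly $K_{\mathcal C\nu}$ components of that dimension, and
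$$\mathcal K_\nu:=\pi_!\mathbb Q_{\mathcal M_\nu}\otimes\mathbb L^{-d_\nu/2}=\bigoplus_{\mathcal C}\mathcal K_{\mathcal C}^{\oplus K_{\mathcal C\nu}}.\tag{6.1}$$

For a local system $V$ with classes $\mathcal C$, put $d(V)=d_{\mathcal C}=-\chi(\Sigma,\jmath_*\mathcal End\,V)$. For irreducible $U$, put $\delta(U)=d(U)/2+1\ge2$. The irreducible local systems with classes exactly $\mathcal C$ form a smooth variety $M^\circ_{\mathcal C}$ of pure dimension $d_{\mathcal C}+2$.

Stratify the semisimple local systems $V_0=\bigoplus U_j^{m_j}$, with the $U_j$ distinct, by the multiplicities $m_j$ and the classes of the $U_j$. The stratum of $V_0$ has dimension $2\sum_j\delta(U_j)$.

**Lemma 6.1.1.** *The fibre of $\mathcal M_\nu$ over $V_0$ has dimension at most $d_\nu/2-\sum_j\delta(U_j)$. The inequality is strict unless every $m_j=1$.*

*Proof.* Filter a point $V$ of the fibre as follows. Having chosen $V_{l-1}$, choose an irreducible subobject $U$ of $V/V_{l-1}$, keeping the previous $U$ whenever possible. Let $V_l/V_{l-1}=U^{a_l}$ be the whole $U$-isotypic part of the socle. Then $\operatorname{Hom}(U^{a_l},V/V_l)$, without flags, has dimension $a_la_{l+1}$ if $U$ is kept at the next step, and is zero otherwise.

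The stack of flagged objects of type $\nu'$ with underlying local system $U^a$ has dimension at most
$$-a^2+\tfrac12(d_{\nu'}-a^2d(U))=\tfrac12d_{\nu'}-a^2\delta(U).$$
By Lemma 5.1.1, the locus with given discrete data has dimension at most
$$\tfrac12d_\nu-\sum_{\text{runs}}\Big(\delta(U)\sum a_l^2-\sum a_la_{l+1}\Big),$$
where a run is a maximal sequence of steps with the same $U$.

In each run, $\sum a_l^2-\sum a_la_{l+1}\ge1$. So the run contributes at least $(\delta(U)-1)\sum a_l^2+1\ge\delta(U)$. Equality requires a single step with $a_l=1$. Every $U_j$ occurs in at least one run. ∎

**Lemma 6.1.2.** *The subset $M_{\mathcal C}^\circ$ is dense in $M_{\mathcal C}$.*

*Proof.* Let $\mathbf x^\nu$ be the leading monomial of $s_{\mathcal C}$. Then $d_\nu=d_{\mathcal C}$, and $\mathcal M_\nu$ maps onto $M_{\mathcal C}$. Every component of $\mathcal M_\nu$ has dimension at least $d_{\mathcal C}+1$, since the relation imposes $n^2-1$ equations.

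Let $V_0\in M_{\mathcal C}$ have $r$ irreducible summands, counted with multiplicity. Any two irreducible local systems satisfy $-\chi(\Sigma,\jmath_*\mathcal Hom(U,U'))\ge2g-2\ge2$. Hence
$$\sum_j\delta(U_j)\le\tfrac12d(V_0)+1-(r-1)^2.$$
Moreover $d(V_0)\le d_{\mathcal C}$, with equality only if $V_0$ has classes $\mathcal C$. By Lemma 6.1.1, the preimage of every stratum other than $M_{\mathcal C}^\circ$ has dimension less than $d_{\mathcal C}+1$. ∎

### 6.2. Proof of Theorem 1.3.3

By (5.1), (5.2) and Lemma 5.2.1, the complexes $\mathcal K_{\mathcal C}$ are pure and lie in perverse degrees at most $0$. Their parts in perverse degree $0$ come from the terms $m=0$. Put $\mathcal U_\nu={}^p\mathcal H^0\mathcal K_\nu$. The computation of §5.4, together with (6.1), gives
$$\sum_\nu H_c(\mathcal U_\nu;q,-t)\,\mathbf x^\nu=\operatorname{Exp}(\mathbb B).\tag{6.2}$$

The summand of $\mathcal U_\nu$ with a given support of dimension $y$ is determined by the sheaf $\mathcal H^{-y}\mathcal K_\nu$ near the generic point of that support. Its stalk is $H_c^{d_\nu-y}$ of the fibre. By Lemma 6.1.1, the support must be a component of the closure of a stratum with all $m_j=1$. The local system is then spanned by the components of the fibre of dimension $d_\nu/2-\sum\delta(U_j)$.

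We list these components over $U_1\oplus\dots\oplus U_r$, where $U_j$ has classes $\mathcal C^{(j)}$. Fix an order of the composition factors and a decomposition $\nu=\sum\nu^{(j)}$ into their types. Since the $U_j$ are distinct, a composition series in this order is unique if it exists, and $H^2=0$ in Lemma 5.1.1. So the corresponding locus is an iterated vector bundle stack over the product of $(B\mathbb G_m)^r$ and the varieties of flags on the $U_j$. It has $\prod_jK_{\mathcal C^{(j)}\nu^{(j)}}$ components of the required dimension.

At the general point of each component, consecutive factors form a non-split extension of local systems. This follows from the last assertion of Lemma 5.1.1, because $H^1(\Sigma,\jmath_*\mathcal H)\ne0$ for $g\ge2$. The local system then has only one composition series. So different choices give different components.

Monodromy only permutes the orders and the attached data. Indeed, centralisers in $\mathrm{GL}_n$ are connected, so the components of the varieties of flags are not permuted along $M_{\mathcal C}^\circ$.

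Put
$$\mathcal G_\nu=\bigoplus_{\mathcal C}\big(IC_{M_{\mathcal C}}\otimes\mathbb L^{-d_{\mathcal C}/2-1}\big)^{\oplus K_{\mathcal C\nu}}\qquad(\nu\neq0).$$
By Lemma 6.1.2 and the finiteness of $\oplus$, the preceding description says that
$$\mathcal U_\nu\cong\bigoplus_{\nu=\nu^{(1)}+\dots+\nu^{(r)}}\oplus_*\big(\mathcal G_{\nu^{(1)}}\boxtimes\dots\boxtimes\mathcal G_{\nu^{(r)}}\big),$$
the sum being over ordered decompositions into non-zero types. Let $G$ be the left side of Theorem 1.3.3. Taking cohomology and using (6.2), we find $\operatorname{Exp}(\mathbb B)=1/(1-G)$. ∎

## 7. Unipotent monodromies on $\mathbb P^1$ with four punctures

Let $g=0$, $k=4$ and $\Gamma=\{1\}$. Then $\mathbb H_1=\prod_is_1(\mathbf x_i)$ and
$$\mathbb H_2=(z^2+w^2)\prod_is_{11}(\mathbf x_i)+\sum_is_2(\mathbf x_i)\prod_{j\ne i}s_{11}(\mathbf x_j).$$
The unipotent cone of $\mathrm{GL}_2$ is rationally smooth, so $\mathcal I_{\mathcal C}=\mathbb Q$ in rank two. Put $L=qt^2$. For the stack of all unipotent quadruples with product $1$, Theorem 1.3.1 gives
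$$H_c(\mathcal M_{\mathcal C};q,t)=\frac{q^2t^4+t^2}{L-1}+\frac{L^3}{(L-1)(L^2-1)}.$$

If instead $\mathcal C_4=\{1\}$, the theorem gives
$$H_c(\mathcal M_{\mathcal C};q,t)=\frac{L^2+L-1}{(L-1)(L^2-1)}.$$
In this case $R_{\mathcal C}$ is the variety of pairs of nilpotent $2\times2$ matrices killing a common line. It has $1+(q+1)(q^2-1)=q(q^2+q-1)$ points over $\mathbb F_q$. Dividing by $|\mathrm{GL}_2(\mathbb F_q)|$ gives the value of the formula at $t=-1$, as it should.
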